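\documentclass[11pt, leqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbf{C}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\h}{\mathbf{H}}
\newcommand{\p}{\mathbf{P}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\SLE}{{\rm SLE}}
\newcommand{\CLE}{{\rm CLE}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Cdim}{Cdim}
\newcommand{\interior}{\mathrm{int}}
\newcommand{\one}{{\bf 1}}
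\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\ee}{\varepsilon}
\newcommand{\kk}{\kappa}
\newcommand{\Uu}{\Upsilon}
\newcommand{\del}{\partial}
\newcommand{\sm}{\setminus}

\begin{document}

\title{The conformal dimension of the CLE carpet and of its round uniformization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the conformal dimension of the $\CLE_\kk$ carpet is bounded below by a constant strictly larger than $1$, uniformly in $\kk \in (8/3,4]$ and including the critical value $\kk=4$. Its local version is a deterministic, strictly decreasing function of $\kk$. The same lower bound holds for every round Sierpi\'nski carpet obtained from CLE by conformal uniformization, although the uniformizing map is not quasisymmetric. We also show that the round carpet determines $\kk$, so that the laws of the round carpets for different $\kk\in(8/3,4]$ are mutually singular. The main step is a series--parallel decomposition of $\CLE_4$, which produces a non-trivial function of finite $q$-variation that is constant inside every loop.
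\end{abstract}

\maketitle

\parindent 0 pt
\setlength{\parskip}{0.2cm plus1mm minus1mm}

\section{Introduction}

The conformal loop ensemble $\CLE_\kk$ \cite{She09,SW12} is a conformally invariant random collection of loops in a simply connected domain. We take $\kk\in(8/3,4]$ and consider the non-nested ensemble $(\ell_k)_{k\geq1}$ in the unit disk $\D$. Its loops are a.s.\ simple, and disjoint from each other and from $\del\D$. The \emph{carpet} $\Uu=\ov\D\sm\bigcup_k\interior(\ell_k)$ is a Sierpi\'nski carpet of Hausdorff dimension $1+2/\kk+3\kk/32<2$ \cite{SSW09,NW11}. The loops can be built from the clusters of a Brownian loop soup of intensity $c(\kk)\in(0,1]$. The value $\kk=4$, where $c=1$, is critical: at any larger intensity the soup has a single cluster and no carpet is left \cite{SW12}.

The carpet $\Uu$ is not quasisymmetrically equivalent to a \emph{round} carpet, that is, one whose complementary components are disks \cite{CLM24}. It can nevertheless be uniformized. Rohde and Werness, and Doherty and Miller \cite{DM25}, proved that $\sum_k\diam(\ell_k)^2<\infty$, which is the hypothesis of a uniformization theorem of Ntalampekos \cite{Nta23}. Aru, Bordereau, Rohde and Werness \cite{ABRW26} have recently shown that the uniformization is a homeomorphism, in the following sense. Enumerate the loops in any order, and let $f_m$ be a conformal map from $\D_m=\D\sm\bigcup_{k\leq m}\ov{\interior(\ell_k)}$ onto $\D$ minus $m$ closed disks which takes $\del\D$ to itself. We call a round carpet $X$ a \emph{round uniformization} of $\Uu$ if some subsequence of such maps converges uniformly on $\Uu$ to a homeomorphism $f\colon\Uu\to X$. By \cite{ABRW26}, one exists a.s. Doherty and Miller asked how the law of the round packing depends on $\kk$. Our results concern the geometry of $\Uu$ and $X$, and its dependence on $\kk$.

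The \emph{conformal dimension} $\Cdim(Y)$ of a metric space $Y$ is the infimum of the Hausdorff dimensions of the spaces quasisymmetrically equivalent to $Y$ \cite{Pan89,MT10}. Conformal maps need not be quasisymmetric up to the boundary, so we also consider the conformally invariant quantity $\Cdim_{\rm loc}(\Uu)=\sup_{r<1}\Cdim(\Uu\cap\ov{B(0,r)})$. Our first main result is the following.

\begin{theorem}\label{thm:cdim}
There is a constant $d_*>1$ such that the following holds for every $\kk\in(8/3,4]$.
\begin{enumerate}[(i)]
\item Almost surely, $\Cdim(\Uu)\geq d_*$, and $\Cdim(X)\geq d_*$ for every round uniformization $X$ of $\Uu$.
\item $\Cdim_{\rm loc}(\Uu)$ is a.s.\ equal to a constant $\fd(\kk)\in[d_*,2)$. The function $\fd$ is strictly decreasing.
\end{enumerate}
\end{theorem}

The lower bound $1$ is trivial, and we know of no better one in the literature for any $\kk$. The usual way to improve on it, which goes back to Pansu \cite{Pan89}, is to find a measure on curves under which every ball of radius $r$ is hit with probability $O(r^\ee)$. Mackay \cite{Mac10} does this in doubling spaces which are annularly linearly connected. CLE has no such uniformity, since its loops come arbitrarily close to each other relative to their size. For $\kk<4$ one can get around this by adding loops to the soup. For $\kk=4$ there is no room to do so, and bottlenecks between loops are exactly borderline, the four-arm exponent being $2$ (see \cite[Section~1.3.3]{ABRW26}). One might therefore expect that $\fd(\kk)\to1$ as $\kk\uparrow4$. Theorem~\ref{thm:cdim} shows instead that the conformal dimension stays away from $1$ up to and including the point at which the carpet disappears.

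To state our second result, let $Y\subset\ov\D$ be a Sierpi\'nski carpet containing $\del\D$. We refer to the components of $\wh\C\sm Y$ as \emph{holes}. A \emph{stream function} for $Y$ is a non-constant continuous function $v\colon\wh\C\to\R$ which is constant on each hole. Let $\CD_n$, for $n\geq0$, be the set of closed dyadic squares of side $2^{-n}$, and put
\begin{equation}\label{eq:def_q}
S_n(v,q)=\sum_{Q\in\CD_n}(\osc_Qv)^q,\qquad
\fq(Y)=\inf\Big\{q\geq1\colon \sum_{n}S_n(v,q)<\infty\text{ for some stream function }v\Big\}.
\end{equation}
M\"obius equivalent carpets have the same exponent $\fq$, since the map between them is bi-Lipschitz near the carpet.

\begin{theorem}\label{thm:kappa}
There are constants $2\leq q^-(\kk)\leq q^+(\kk)<\infty$, for $\kk\in(8/3,4]$, with $q^+(\kk)<q^-(\wt\kk)$ whenever $\kk<\wt\kk$, such that a.s.
\[\fq(\Uu)\in[q^-(\kk),q^+(\kk)]\quad\text{and}\quad\fq(X)\in[q^-(\kk),q^+(\kk)]\ \text{ for every round uniformization $X$ of $\Uu$.}\]
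\end{theorem}

Thus $\kk$ can be read off from the M\"obius class of the round carpet. The laws of the round carpets for different values of $\kk$ are therefore mutually singular, however the uniformizations are selected. This answers the question of \cite{DM25} in the simple regime, in the sense that the dependence on $\kk$ is injective. As the intervals are disjoint, all but countably many of them are points, and for such $\kk$ we have $\fq(X)=\fq(\Uu)$ a.s. We do not compute $\fd(\kk)$, and we do not know whether $\Cdim(X)=\fd(\kk)$. The gaskets $\kk\in(4,8)$, and the axiomatic characterisation also asked for in \cite{DM25}, are not treated here.

Conformal dimension has been studied for several other random fractals, including fractal percolation \cite{RS21}, the Brownian graph \cite{BHL23}, and the Brownian sphere and tree \cite{MT26a,MT26b}. The sum in \eqref{eq:def_q} is a Besov norm. Its relation to conformal dimension comes from work of Bourdon and Pajot \cite{BP03}, and Bourdon and Kleiner \cite{BK15} use such functions, constant on peripheral sets, on boundaries of hyperbolic groups. The energy with which we pass between $\Uu$ and $X$ is a form of Schramm's transboundary extremal length \cite{Sch95}.

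\subsection*{Notation}
We write $\osc_Av$ for the diameter of $v(A)$, and $tQ$ for the square concentric with $Q$ and $t$ times as large. A \emph{circle domain} is $\D$ minus finitely many disjoint closed disks. The constant $C$ may change from line to line. Events asserting the existence of a function or a metric are analytic, and we work on complete probability spaces.

\subsection*{Outline}
Section~\ref{sec:prelims} collects the facts we need about CLE and Brownian excursions. Section~\ref{sec:stream} is deterministic. There we show that $\Cdim\geq\fq/(\fq-1)$, and that stream functions can be moved between $\Uu$ and $X$. The heart of the paper is Section~\ref{sec:critical}, where we build a stream function for $\CLE_4$. We cut a quadrilateral along the loops which hit a fixed cross-cut. This leaves two channels in parallel, and each of them is a random number of copies of the original quadrilateral in series. These numbers have tails of order $a^{-1/2}$, which is too heavy for a first moment argument. They are, however, large together only as often as if they were independent. This is just enough, provided that we decide how to share the increment of the function between the channels after looking inside both. In Section~\ref{sec:proof} we show that removing loops from the soup strictly improves a stream function, and we prove the two theorems.

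\section{Preliminaries}\label{sec:prelims}

\subsection{Conformal loop ensembles}\label{subsec:cle}
We recall the following from \cite{SW12}. Take a Brownian loop soup in a simply connected domain $D$ with intensity $c(\kk)=(3\kk-8)(6-\kk)/(2\kk)$. The filled closures of its outermost clusters are disjoint closed Jordan domains, and their boundaries form a $\CLE_\kk$ in $D$. If $D=\D$, only finitely many of them have diameter larger than any given $\ee>0$. Since $c$ is increasing, this construction couples the ensembles so that the holes grow with $\kk$ and with $D$.

The \emph{restriction property} is the following. Let $A$ be a closed set such that the components of $D\sm A$ are simply connected, and remove from $D\sm A$ the closed interiors of the loops which meet $A$. Given these loops, the others form independent $\CLE_\kk$'s in the components of what is left. By cutting repeatedly, we obtain:
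\begin{equation}\label{eq:copies}
\text{there are disjoint domains in $\D$ whose loops are conformal images of infinitely many i.i.d.\ $\CLE_\kk$'s.}
\end{equation}

\begin{theorem}[{\cite[Theorems~1.1 and~1.2, Proposition~1.4]{ABRW26}}]\label{thm:abrw}
Let $\kk\in(8/3,4]$. A.s.\ $\Uu$ has a round uniformization. Moreover, each moment of $\sum_\ell\diam(\ell)^2$, where the sum is over a $\CLE_\kk$ in $U$, is bounded uniformly over simply connected domains $U\subset\D$.
\end{theorem}

For a family $\CH$ of Jordan curves we put
\[\Lambda_n(\CH)=1+\max_{Q\in\CD_n}\sum_{\ell\in\CH\colon\ell\cap Q\neq\emptyset}\min(1,2^n\diam\ell)^2,\]
and we write $\Lambda_n(\Uu)$ when $\CH$ consists of the loops and $\del\D$. If $\CH$ is the boundary of a circle domain, then $\Lambda_n(\CH)$ is bounded by a universal constant, by comparing areas.

\begin{lemma}\label{lem:local_sum}
Almost surely, $\Lambda_n(\Uu)=2^{o(n)}$.
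\end{lemma}
\begin{proof}
Let $Q\in\CD_n$ have centre $z$ and side $r$, and let $U=B(z,8r)\cap\D$. Let $N$ be the number of Brownian loops which meet $B(z,4r)$ and leave $U$. Each dyadic range of diameters contributes a bounded mass, so $N$ is Poisson with mean $O(n+1)$.

Suppose that a CLE loop $\ell$ meets $Q$ and that its cluster contains none of these $N$ loops. Follow a chain of Brownian loops in the cluster from $B(z,r)$ until it first leaves $B(z,4r)$, if it does. We find a cluster of the soup restricted to $U$ of diameter at least $\min(r,\diam\ell)$. It is surrounded by a loop of the CLE in $U$, which lies in $\ov{\interior(\ell)}$. Different loops $\ell$ thus give different loops of the CLE in $U$. Hence the sum at $Q$ is at most $1+N+r^{-2}\sum\diam^2$, the last sum being over the CLE in $U$. By Theorem~\ref{thm:abrw} and scaling, its $k$th moment is $O((n+1)^k)$ for every $k$. We conclude by a union bound over the $O(4^n)$ squares and the Borel--Cantelli lemma.
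\end{proof}

\begin{lemma}\label{lem:surround}
For each $c>0$ there is $\beta\in(0,1)$ with the following property. If $r<1$ and $Q\in\CD_n$ meets $\ov{B(0,r)}$, the probability that no loop of a soup of intensity $c$ in $\D$ surrounds $3Q$ is at most $C_r2^{-\beta n}$.
\end{lemma}
\begin{proof}
There are $n-O_r(1)$ disjoint concentric dyadic annuli in $\D$ around $3Q$. Independently, each contains a loop surrounding its centre with the same positive probability.
\end{proof}

\subsection{Brownian excursions}
Let $\mu_D$ be the Brownian excursion measure in $D$ \cite[Chapter~5]{Law05}, normalised so that in $\h$ the excursions from $dx$ to $dy$ have mass $(x-y)^{-2}\,dx\,dy$. It is conformally invariant. If $D'\subset D$ agrees with $D$ near a boundary arc, the excursions from this arc, stopped on leaving $D'$, are distributed according to $\mu_{D'}$.

For disjoint closed arcs $A,B$ of prime ends, let $s_D(A,B)$ be the mass of the excursions from $A$ to $B$. Since $s_\h((-\infty,0],[x,y])=\log(y/x)$ for $0<x<y$, this number determines $(D,A,B)$ up to conformal maps. If $g$ maps the complement in $\h$ of a hull disjoint from $[x,y]$ conformally onto $\h$, then the excursions from $[x,y]$ to itself which hit the hull have mass
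\begin{equation}\label{eq:exc_mass}
\int_x^y\!\!\int_x^y\Big(\frac1{(a-b)^2}-\frac{g'(a)g'(b)}{(g(a)-g(b))^2}\Big)da\,db=-\log\frac{g'(x)g'(y)(y-x)^2}{(g(y)-g(x))^2}.
\end{equation}

The right boundary of a Poisson process of intensity $\alpha\mu_\h$ of excursions from $(-\infty,0]$ to itself is a one-sided restriction sample of exponent $\alpha$ \cite{Wer05}. The case $\kk=4$ of the main theorem of Werner and Wu therefore reads as follows.

\begin{theorem}[\cite{WW13}]\label{thm:ww}
Add to this Poisson process all the loops of an independent $\CLE_4$ in $\h$ which it hits. The right boundary of the resulting set is an $\SLE_4(\rho)$ from $0$ to $\infty$ with force point at $0^-$, where $\rho=4\sqrt\alpha-2$.
\end{theorem}

\subsection{Quasisymmetric metrics}

\begin{lemma}\label{lem:cover}
Let $A\subset\C$ be compact, and let $d$ be a metric on $A$ which is quasisymmetrically equivalent to the Euclidean one and has Hausdorff dimension less than $p$. Put $\delta(Q)=\diam_d(A\cap3Q)$. For all $\ee>0$ and $n_0$ there is a family $\CC\subset\bigcup_{n\geq n_0}\CD_n$ of squares meeting $A$ such that $\sum_{Q\in\CC}\delta(Q)^p<\ee$ and the sets $3Q$ cover all but countably many points of $A$.
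\end{lemma}
\begin{proof}
Cover $A$ by countably many subsets $E$ with $\sum\diam_d(E)^p$ small, and discard the singletons. Each remaining $E$ lies in $3Q$ for a square $Q$ which meets it and has side comparable to its Euclidean diameter. Quasisymmetry gives $\delta(Q)\leq C\diam_d(E)$ \cite[Proposition~10.8]{Hei01}.
\end{proof}

\section{Stream functions and uniformization}\label{sec:stream}

This section is deterministic. We begin by extracting curves from a stream function.

\begin{lemma}\label{lem:levels}
Let $v$ be a stream function for $Y$. There are a non-degenerate interval $[t_0,t_1]$ and continua $\gamma_t\subset\{v=t\}$, $t\in[t_0,t_1]$, which lie in a fixed compact subset of $\D$ and have diameters bounded below. All but countably many of them lie in $Y$. There is also a stream function $\wh v$ such that, if $A$ is connected and $\osc_A\wh v>y\geq0$, then $A$ meets two continua $\gamma_t,\gamma_{t'}\subset Y$ with $|t-t'|>y$.
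\end{lemma}
\begin{proof}
We may assume that $v(\infty)<t_0<t_1<v(z_0)$ for some $z_0$. Let $F_t$ be the component of $\{v>t\}$ containing $z_0$, together with the bounded components of its complement. These simply connected domains decrease with $t$ and contain a fixed disk around $z_0$. Put $\gamma_t=\del F_t$. Then $v=t$ on $\gamma_t$, so $\gamma_t\subset Y$ unless $t$ is the value of $v$ on a hole.

Let $\wh v(z)$ be the length of the interval $\{t\in[t_0,t_1]\colon z\in F_t\}$. If $z,z'\in A$, then $A$ meets $\gamma_t$ for all $t$ in an interval of length $|\wh v(z)-\wh v(z')|$. This is the last assertion. It also gives $\osc_A\wh v\leq\osc_Av$, so $\wh v$ is continuous and constant on holes. Finally, $\wh v(z_0)\neq\wh v(\infty)$.
\end{proof}

The next lemma is a variant of the modulus argument of Pansu and Bourdon (see \cite[Chapter~4]{MT10}).

\begin{lemma}\label{lem:cdim}
If $q>1$ and $q>\fq(Y)$, then $\Cdim(Y\cap\ov{B(0,r)})\geq q/(q-1)$ for some $r<1$.
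\end{lemma}
\begin{proof}
Take a stream function $v$ with $\sum_nS_n(v,q)<\infty$, and choose $r<1$ so that $\ov{B(0,r)}$ contains every $\gamma_t$. Let $p=q/(q-1)$. Suppose that $A=Y\cap\ov{B(0,r)}$ carries a metric $d$ as in Lemma~\ref{lem:cover}, and take $\CC$ from that lemma. For a.e.\ $t\in[t_0,t_1]$, the continuum $\gamma_t$ lies in $A$ and has $d$-diameter at least some fixed $b>0$. Its image under $d(x,\cdot)$, for a suitable $x\in\gamma_t$, is an interval of length at least $b$. It follows that $b\leq\sum_{Q\in\CC}\delta(Q)\one_{t\in v(3Q)}$. Integrating in $t$ and applying H\"older's inequality,
\[b(t_1-t_0)\leq\sum_{Q\in\CC}\delta(Q)\osc_{3Q}v\leq9\ee^{1/p}\Big(\sum_nS_n(v,q)\Big)^{1/q}.\]
This is false for small $\ee$.
\end{proof}

Sums over squares are not conformally invariant, so we compare them with an energy which is. For a function $u$ on the closure of a domain $G$ and a family $\CH$ of curves in $\ov G$, let
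\[\CE(u;G,\CH)=\int_G|\nabla u|^2+\sum_{\ell\in\CH}(\osc_\ell u)^2.\]

\begin{lemma}\label{lem:approx}
Let $v$ be a stream function, $q\geq1$ and $0<\ee<\osc_{\wh\C}v$. There is a Lipschitz function $u$ with $|u-v|\leq\ee$ such that, for every countable family $\CH$ of Jordan curves in $\ov\D$ on each of which $v$ oscillates by at most $\ee$,
\[\CE(u;\C,\CH)\leq C_q\,\ee^{2-q}\sum_n\Lambda_n(\CH)S_n(v,q).\]
\end{lemma}
\begin{proof}
Let $r(z)$ be the supremum of the radii $r$ such that $\osc_{B(z,r)}v\leq\ee$. This function is positive and $1$-Lipschitz, and $r(z)\leq|z|+1$. The Whitney construction gives points $z_j$ such that the disks $B_j=B(z_j,r_j/5)$, where $r_j=r(z_j)$, have bounded overlap. It also gives a smooth partition of unity $(\psi_j)$, with $\psi_j$ supported in $B_j$ and $|\nabla\psi_j|\leq C/r_j$. Put $u=\sum_jv(z_j)\psi_j$. Then $|u-v|\leq\ee$ and $|\nabla u(z)|\leq C\ee/r(z)$, and $u$ is constant outside $B(0,2)$.

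We need only consider those $j$ for which $B_j$ meets $B(0,2)$. These have $r_j\leq4$, and we define $n_j\geq0$ by $2^{-n_j}\in(r_j/8,r_j/4]$. The disk $B_j$ contributes at most $C\ee^2$ to the integral. If $\ell\in\CH$ meets $B_j$, then $\osc_\ell u\leq C\ee\min(1,\diam(\ell)/r_j)$. This follows from the gradient bound if $\diam\ell\leq r_j/4$, and from $\osc_\ell u\leq3\ee$ otherwise. Hence
\[\CE(u;\C,\CH)\leq C\ee^2\sum_j\Lambda_{n_j}(\CH).\]
Now $v$ oscillates by more than $\ee$ on $B(z_j,2r_j)$. So it oscillates by more than $\ee/C$ on one of the boundedly many squares of $\CD_{n_j}$ which meet this disk. Each square arises from boundedly many $j$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:count}
Let $G$ be either $\C$ or a bounded domain whose boundary is a finite family $\CH$ of disjoint Jordan curves, with $\CH=\emptyset$ in the first case. Let $\Lambda_n\geq\Lambda_n(\CH)$. Let $w$ be continuous on $\ov G$ and locally Lipschitz in $G$, with $\osc_\ell w\leq\ee$ for all $\ell\in\CH$. Call $Q\in\CD_n$ \emph{active} if there are two continua in $\ov G$, each meeting $3Q$ and not contained in $5Q$, whose images under $w$ are at distance at least $26\Lambda_n\ee$. There is a universal constant $C$ such that:
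\begin{enumerate}[(i)]
\item each $\CD_n$ contains at most $C\ee^{-2}\CE(w;G,\CH)$ active squares;
\item if $G$ is $\C$ or a circle domain, the same bound holds for the number of active squares in $\bigcup_n\CD_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\lambda_\ell=\osc_\ell w$, and let $Q\in\CD_n$ be active, with side $r$. For $t\in(3,5)$ the curve $\del(tQ)$ meets both continua. Follow it from one to the other, jumping from the first to the last visit of each component of $\wh\C\sm G$. For a.e.\ $t$ we get
\[26\Lambda_n\ee\leq\int_{G\cap\del(tQ)}|\nabla w|\,ds+\sum_{\ell\cap\del(tQ)\neq\emptyset}\lambda_\ell.\]
At most $25\Lambda_n$ curves of diameter at least $r$ meet $5Q$, and they contribute at most $25\Lambda_n\ee$. Let $\CH_Q$ be the set of the other curves which meet $5Q$. Each of these meets $\del(tQ)$ for at most a fraction $\diam(\ell)/r$ of the values of $t$. Averaging over $t$ gives
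\begin{equation}\label{eq:active}
\Lambda_n\ee\leq\frac1r\int_{G\cap5Q}|\nabla w|+\sum_{\ell\in\CH_Q}\lambda_\ell\frac{\diam\ell}{r}.
\end{equation}
By Cauchy--Schwarz, $\Lambda_n^2\ee^2\leq C\Lambda_n\big(\int_{G\cap5Q}|\nabla w|^2+\sum_{\CH_Q}\lambda_\ell^2\big)$. Summing over $Q\in\CD_n$ proves (i).

For (ii), let $g$ equal $|\nabla w|$ on $G$, equal $\lambda_\ell/\diam\ell$ on the bounded complementary disk with boundary $\ell$, and vanish elsewhere. Then $\int g^2\leq\CE(w;G,\CH)$. By \eqref{eq:active} we have $\int_{7Q}g\geq\ee r/C$, so the maximal function satisfies $Mg\geq\ee/(Cr)$ on $Q$. For any finite family of active squares, the sum $\sum_Q\one_Q/\mathrm{Area}(Q)$ is a.e.\ at most $4/3$ times its largest term, and hence at most $C\ee^{-2}(Mg)^2$. We integrate and apply the maximal inequality in $L^2$.
\end{proof}

Now let $X=f(\Uu)$ be a round uniformization. We extend $f$ to a homeomorphism of $\wh\C$ taking holes to holes \cite{Why58}, and each $f_m$ to a homeomorphism between the closures of $\D_m$ and of $G_m=f_m(\D_m)$. Let $\CE(u)$ denote $\CE(u;\C,\CH)$ where $\CH$ consists of the loops and $\del\D$. We say that a stream function $v$ for $\Uu$ is \emph{$q$-approximable} if, for all large $k$, there are Lipschitz functions $u_k$ with
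\begin{equation}\label{eq:approximable}
|u_k-v|\leq2^{-k},\qquad\CE(u_k)=O(2^{k(q-2)}).
\end{equation}

\begin{proposition}\label{prop:transfer}
\begin{enumerate}[(i)]
\item If $\Uu$ has a $q$-approximable stream function, then $\fq(\Uu)\leq q$ and $\fq(X)\leq q$.
\item If $\Lambda_n(\Uu)=2^{o(n)}$ and $\fq(X)<q$, then $\Uu$ has a stream function $v$ with $S_n(v,q)\leq2^{o(n)}$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Let $v$ be $q$-approximable, and take $\gamma_t$ and $\wh v$ from Lemma~\ref{lem:levels}. Then $\wt v=\wh v\circ f^{-1}$ is a stream function for $X$. Choose $n_0$ so that no $f(\gamma_t)$ fits inside $7Q$ when $Q\in\CD_n$ and $n\geq n_0$. Let $\ee=2^{-k}$. Consider a finite family of such squares with $\osc_Q\wt v>C_1\ee$, where $C_1$ is a large universal constant. Each of them meets $f(\gamma_t)$ and $f(\gamma_{t'})$ for some $\gamma_t,\gamma_{t'}\subset\Uu$ with $|t-t'|>C_1\ee$. If $m$ is far enough along the subsequence, then $f_m(\gamma_t)$ and $f_m(\gamma_{t'})$ meet $3Q$ and leave $5Q$.

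The function $w=u_k\circ f_m^{-1}$ is within $\ee$ of $t$ on $f_m(\gamma_t)$, and oscillates by at most $2\ee$ on each boundary circle of $G_m$. By conformal invariance, its energy on $G_m$ is at most $\CE(u_k)$. Lemma~\ref{lem:count}(ii), with $2\ee$ in place of $\ee$, shows that our family has $O(2^{kq})$ elements. Summing over $k$, we get $\sum_nS_n(\wt v,q')<\infty$ for all $q'>q$. The same argument with $G=\C$ and $w=u_k$ shows that $\fq(\Uu)\leq q$.

(ii) Choose $q_1<q$ and a stream function $\wt v$ for $X$ with $\sum_nS_n(\wt v,q_1)<\infty$. Apply Lemma~\ref{lem:levels} to $v=\wt v\circ f$. For $0<\ee<\osc_{\wh\C}\wt v$, let $\wt u$ be the approximation of $\wt v$ given by Lemma~\ref{lem:approx}. For large $m$ in the subsequence, $|\wt v\circ f_m-v|\leq\ee/2$ on $\Uu$. In particular, $\wt v$ oscillates by at most $\ee$ on each boundary circle of $G_m$. As $\Lambda_n$ is universally bounded for circle domains, the energy of $\wt u$ on $G_m$ is at most $C\ee^{2-q_1}$, with $C$ independent of $m$ and $\ee$.

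The function $w=\wt u\circ f_m$ has the same energy on $\D_m$, and $|w-v|\leq2\ee$ on $\Uu$. Apply Lemma~\ref{lem:count}(i) to $w$ and the continua $\gamma_t$, with $4\ee$ in place of $\ee$ and $\Lambda_n=\Lambda_n(\Uu)$. For all $n$ large enough that no $\gamma_t$ fits inside $5Q$, we get
\[\#\{Q\in\CD_n\colon\osc_Q\wh v>C_1\Lambda_n\ee\}\leq C\ee^{-q_1}.\]
Since $\ee$ is arbitrary and $\wh v$ is bounded, $S_n(\wh v,q)\leq C\Lambda_n^{q_1}=2^{o(n)}$.
\end{proof}

\section{A stream function for the critical carpet}\label{sec:critical}

Throughout this section $\kk=4$. We will prove the following.

\begin{proposition}\label{prop:critical}
There is a constant $q_0<\infty$ such that the $\CLE_4$ carpet a.s.\ has a $q_0$-approximable stream function.
\end{proposition}

\subsection{Two channels}\label{subsec:channels}
Let $I_1=\{e^{i\theta}\colon|\theta-\pi|\leq\pi/4\}$, $I_2=-I_1$ and $s_*=s_\D(I_1,I_2)$. Let $\sigma$ be the diameter $[-i,i]$, and let $K$ be the union of $\sigma$ and the closed interiors of the loops which meet it. This set is compact and connected, and it meets $\del\D$ only at $\pm i$. Let $\Omega_1$ and $\Omega_2$ be the components of $\D\sm K$ adjacent to the left and right open half-circles. They are simply connected. For $e=1,2$, let $J_e$ be the closed arc of prime ends of $\Omega_e$ complementary to that half-circle. We measure the length of the channel between $I_e$ and $K$ by
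\[s_e=s_{\Omega_e}(I_e,J_e)=\mu_\D[\text{excursions which start in $I_e$ and hit $K$}],\qquad N_e=\lceil s_e/s_*\rceil.\]

\begin{lemma}\label{lem:tail}
There is a constant $C_0$ such that $\p[N_1>a,\,N_2>b]\leq C_0(ab)^{-1/2}$ for all $a,b>0$.
\end{lemma}

A single loop may come close to both $I_1$ and $I_2$, so $N_1$ and $N_2$ are not independent. We test both channels with sparse Poisson processes of excursions. The estimate we need is a continuum form of Lupu's formula for connection probabilities of the free field \cite{Lup16} (see also \cite{ALS20}), and we include a short proof.

\begin{lemma}\label{lem:lupu}
Let $A,B$ be disjoint closed arcs of $\del\D$. Let $\Xi$ be a Poisson process of intensity $\alpha\mu_\D$ of excursions from $A$ to itself, independent of the $\CLE_4$. Let $F$ be the union of $A$, these excursions, and the closed interiors of the loops they hit. Let $m$ be the mass of the excursions from $B$ to itself which hit $F$. Then for all $\alpha'>0$,
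\[\E[1-e^{-\alpha'm}]\leq2\sqrt{\alpha\alpha'}\,s_\D(A,B).\]
\end{lemma}
\begin{proof}
Map to $\h$ so that $A=(-\infty,0]$ and $B=[x,y]$. By Theorem~\ref{thm:ww}, the right boundary of $F$ is an $\SLE_4(\rho)$ curve $\eta$ with $1+\rho/2=2\sqrt\alpha$. It does not hit $(0,\infty)$. Let $g_t$ be its Loewner maps. The driving function $W$ and the force point $O\leq W$ satisfy
\[dW_t=2\,d\mathsf B_t+\frac{\rho\,dt}{W_t-O_t},\qquad dO_t=\frac{2\,dt}{O_t-W_t},\]
where $\mathsf B$ is a Brownian motion. Write $V^x=g_t(x)-W_t$ and $U=O_t-W_t$. By It\^o's formula,
\[d\log V^x=\frac{\rho\,dt}{UV^x}-\frac{2\,d\mathsf B}{V^x},\qquad d\log(V^x-U)=-\frac{2\,dt}{UV^x},\]
and likewise for $y$. Therefore
\[M_t=\log\frac{V^x}{V^y}+\frac\rho2\log\frac{V^x-U}{V^y-U}\]
is a local martingale with $d\langle M\rangle_t=4(1/V^x-1/V^y)^2dt$. Since $V^x/V^y\leq(V^x-U)/(V^y-U)\leq1$ and $\rho>-2$, we have $M_t\leq0$. Also $M_0=-2\sqrt\alpha\,s_\D(A,B)$.

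Let $m_t$ be the mass of the excursions from $B$ to itself which hit $\eta([0,t])$. Differentiating \eqref{eq:exc_mass} gives $dm_t=2(1/V^x-1/V^y)^2dt$, so $\langle M\rangle_t=2m_t$. Hence $\exp(\sqrt{\alpha'}M_t-\alpha'm_t)$ is a bounded martingale, and
\[\E[e^{-\alpha'm_t}]\geq e^{\sqrt{\alpha'}M_0}\geq1-2\sqrt{\alpha\alpha'}\,s_\D(A,B).\]
We conclude by letting $t\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tail}]
\textit{Step 1. Testing with excursions.} Let $A_1=\{e^{i\theta}\colon|\theta-\pi|\leq3\pi/8\}$ and $A_2=-A_1$. The set of points from which $A_e$ has harmonic measure at most $1/2$ is at positive distance from $I_e$. So the excursions from $I_e$ which reach it have finite mass $C_1$. By the strong Markov property at the hitting time of $K$, the excursions from $A_e$ to itself which hit $K$ have mass at least $(s_e-C_1)/2$.

Let $a_1,a_2\geq2C_1$. Take independent Poisson processes $\Xi_e$ of excursions from $A_e$ to itself with intensities $\mu_\D/a_e$, and define $F_e$ as in Lemma~\ref{lem:lupu}. Let $H_e$ be the event that $F_e$ meets $\sigma$. It occurs whenever $\Xi_e$ hits $K$. Given the CLE, $H_1$ and $H_2$ are independent, and $H_e$ has probability at least $1-e^{-1/4}$ if $s_e>a_e$. Thus
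\begin{equation}\label{eq:test}
\p[s_e>a_e]\leq C\p[H_e],\qquad\p[s_1>a_1,\,s_2>a_2]\leq C\p[H_1\cap H_2].
\end{equation}

\textit{Step 2. One channel.} Let $B=\{e^{i\theta}\colon|\theta|\leq9\pi/16\}$. This arc is disjoint from $A_1$ and contains $\pm i$ in its interior. The excursions from $B$ to itself which separate $A_1$ from $\sigma$ have positive mass, and on $H_1$ they all hit the connected set $F_1$. Lemma~\ref{lem:lupu} with $\alpha'=1$ gives $\p[H_1]\leq Ca_1^{-1/2}$. By symmetry, $\p[H_2]\leq Ca_2^{-1/2}$.

\textit{Step 3. Both channels.} By Lemma~\ref{lem:lupu}, the probability that $\Xi_2$ hits $F_1$ is at most $C(a_1a_2)^{-1/2}$. Now condition on $\Xi_1$ and the loops it hits. Let $G$ be the component of $\D\sm F_1$ adjacent to $A_2$. By restriction, the loops in $G$ form a $\CLE_4$ in $G$. Let $F_2'$ be the union of $A_2$, the excursions of $\Xi_2$ which stay in $G$, and the closed interiors of the loops they hit. By the loop soup coupling of the ensembles in $G$ and in $\D$, the conditional probability that $F_2'$ meets $\sigma$ is at most $\p[H_2]$. If $\Xi_2$ does not hit $F_1$, then $F_2=F_2'$. Hence
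\[\p[H_1\cap H_2]\leq C(a_1a_2)^{-1/2}+\p[H_1]\p[H_2]\leq C(a_1a_2)^{-1/2}.\]
With \eqref{eq:test}, this proves the lemma when $a$ and $b$ are both large. If just one of them is large we use Step 2, and if neither is, we increase $C_0$.
\end{proof}

\subsection{The recursion}
A \emph{cell} is a simply connected domain with an ordered pair of disjoint closed boundary arcs $A,B$ such that $s(A,B)=s_*$, together with the loops in this domain. Every cell can be mapped conformally onto $(\D,I_1,I_2)$. We call the image its \emph{standard form}.

The root cell is $(\D,I_1,I_2)$ with our $\CLE_4$. Its children are defined as follows. The measure $s_{\Omega_e}(\cdot,J_e)$ on the complement of $J_e$ has no atoms and has infinite mass. We can therefore cover $I_e$, by a rule depending only on $K$, with $N_e$ closed arcs $I_{e,i}$ such that $s_{\Omega_e}(I_{e,i},J_e)=s_*$. The \emph{children of type $e$} are the cells $(\Omega_e,I_{e,i},J_e)$ for $1\leq i\leq N_e$. The children $\omega_{e,i}$ of any other cell $\omega$ are defined by applying the same construction to its standard form. This gives an infinite, locally finite tree of cells.

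By restriction and conformal invariance, given $K$, the standard form of each child of the root is a $\CLE_4$ in $\D$. Moreover, the children of type $1$ are conditionally independent of those of type $2$. Children of the same type share their loops, and we will use no independence between them.

Let $T(\omega)=1+\sum_\ell\diam(\ell)^2$, computed in the standard form of $\omega$. Fix $q>2$. Set $R_0=0$ and
\begin{equation}\label{eq:recursion}
R_{j+1}(\omega)=T(\omega)+\min\big\{Z_1,\ Z_2,\ 2^{-q}(Z_1+Z_2)\big\},\qquad\text{where } Z_e=\sum_iR_j(\omega_{e,i}).
\end{equation}
The three terms correspond to using the first channel, using the second, and using both equally. By induction $R_j$ increases with $j$. Its limit $R$ satisfies \eqref{eq:recursion} with $R$ in place of $R_j$ and $R_{j+1}$.

\begin{lemma}\label{lem:finite}
If $q$ is large enough, then a.s.\ $R(\omega)<\infty$ for every cell $\omega$.
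\end{lemma}
\begin{proof}
Let $L=2\sqrt2\,\E[T^{1/2}]$, which is finite by Theorem~\ref{thm:abrw}. We show by induction that at the root
\begin{equation}\label{eq:induction}
\p[R_j>t]\leq Lt^{-1/2}\quad\text{for all }t>0.
\end{equation}
Assume this for $j$. Then $\E[\min(R_j,t)]\leq2Lt^{1/2}$. If $Z_e>t$, then $\sum_i\min(R_j(\omega_{e,i}),t)\geq t$. So Markov's inequality gives
\[\p[Z_e>t\,|\,K]\leq\min(1,2Lt^{-1/2}N_e).\]
Let $t_1,t_2>0$ and $x_e=2Lt_e^{-1/2}$. By conditional independence and Lemma~\ref{lem:tail},
\begin{align*}
\p[Z_1>t_1,\,Z_2>t_2]&\leq\E[\min(1,x_1N_1)\min(1,x_2N_2)]\\
&=\int_0^1\!\!\int_0^1\p\Big[N_1>\frac{y_1}{x_1},\,N_2>\frac{y_2}{x_2}\Big]dy_1\,dy_2\leq4C_0\sqrt{x_1x_2}=8C_0L(t_1t_2)^{-1/4}.
\end{align*}
If the minimum in \eqref{eq:recursion} exceeds $t/2$, then both $Z_1$ and $Z_2$ exceed $t/2$, and one of them exceeds $2^{q-2}t$. Therefore
\[\p[R_{j+1}>t]\leq\p[T>t/2]+16C_0L(2^{q-3}t^2)^{-1/4}\leq\Big(\frac12+16C_02^{-(q-3)/4}\Big)Lt^{-1/2}.\]
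This closes the induction once $16C_02^{-(q-3)/4}\leq1/2$. Thus $R<\infty$ a.s.\ at the root, and hence at each of the countably many cells.
\end{proof}

Note that the exponent $1/2$ in Lemma~\ref{lem:tail} is exactly what makes the bound linear in $L$ and of order $t^{-1/2}$. With any smaller exponent the induction would fail.

\subsection{Construction of the function}

\begin{proof}[Proof of Proposition~\ref{prop:critical}]
Fix $q=q_0$ as in Lemma~\ref{lem:finite}.

\textit{Step 1. Gluing.} Call a function on a cell \emph{admissible} if, in standard form, it is locally Lipschitz, takes values in $[0,1]$, vanishes near $I_1$, and equals $1$ near $I_2$. Define its energy to be
\[\CE^*(w)=\int|\nabla w|^2+\sum_\ell\big(\osc_{\ov{\interior(\ell)}}w\big)^2,\]
where the integral and the sum are over the cell. This is conformally invariant. Fix an admissible Lipschitz function $w_*$ on $(\D,I_1,I_2)$. Transported to a cell $\omega$, it has energy at most $CT(\omega)$.

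Suppose that we have admissible functions $w_{e,i}$ on the children of a cell, which we put in standard form. Let $W_e=\min_iw_{e,i}$ on $\Omega_e$, and $W_e=1$ on $\D\sm\Omega_e$. Every $w_{e,i}$ equals $1$ near $J_e$, so $W_e=1$ near each point of $\del\Omega_e\cap\D$, and $W_e$ is locally Lipschitz. It vanishes near $I_e$, because the arcs $I_{e,i}$ cover $I_e$. It equals $1$ on $\sigma$ and on the other half-disk. Hence the three functions
\begin{equation}\label{eq:options}
W_1,\qquad1-W_2,\qquad\tfrac12(W_1+1-W_2)
\end{equation}
are admissible. The oscillation of a minimum is at most the largest of the oscillations, and the closed interior of each loop is either contained in $\Omega_e$ or disjoint from it. Therefore $\CE^*(W_e)\leq\sum_i\CE^*(w_{e,i})$. Since $\Omega_1\cap\Omega_2=\emptyset$, the third function in \eqref{eq:options} has energy $\frac14(\CE^*(W_1)+\CE^*(W_2))$.

\textit{Step 2. Choosing the channels.} Fix a cell $\omega_0$ and give it weight $1$. We give weights to some of its descendants as follows. If $\omega$ has weight $\phi$, choose a term which attains the minimum in the equation \eqref{eq:recursion} for $R(\omega)$. If it is $Z_e$, give weight $\phi$ to the children of type $e$, and no weight to the others. If it is the third term, give weight $\phi/2$ to all the children. In each case
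\[\phi(\omega)^qR(\omega)=\phi(\omega)^qT(\omega)+\sum_{\text{weighted children }\omega'}\phi(\omega')^qR(\omega').\]
Iterating this, we get
\begin{equation}\label{eq:total}
\sum_{\text{weighted }\omega}\phi(\omega)^qT(\omega)\leq R(\omega_0)<\infty.
\end{equation}
As $T\geq1$, only finitely many cells have weight at least any given $2^{-k}$.

\textit{Step 3. The approximations.} Fix $k\geq1$. Call a cell \emph{terminal} if it has weight $2^{-k}$ and its parent has weight $2^{-k+1}$. Put $w^k_\omega=w_*$ on each terminal cell. Then work up the finite tree of cells of larger weight. At each of them, let $w^k_\omega$ be the function in \eqref{eq:options} which corresponds to the term chosen in Step 2. By Step 1 and induction up this tree, for all $l>k$ and every loop $\ell$ of $\omega$,
\[\phi(\omega)|w^k_\omega-w^l_\omega|\leq2^{-k},\qquad\phi(\omega)\osc_{\ov{\interior(\ell)}}w^k_\omega\leq2^{-k},\qquad\phi(\omega)^2\CE^*(w^k_\omega)\leq C4^{-k}\sum_{\omega'}T(\omega').\]
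Here the sum is over the terminal cells $\omega'$ equal to or descended from $\omega$. For the first two bounds in the third case of \eqref{eq:options}, we use that a given point or loop lies in at most one of $\Omega_1$ and $\Omega_2$. Taking $\omega=\omega_0$ and using \eqref{eq:total}, we get $\CE^*(w^k_{\omega_0})\leq C2^{k(q-2)}R(\omega_0)$.

\textit{Step 4. Conclusion.} Carry out Steps 2 and 3 with $\omega_0$ equal to each type $1$ child of the root, and form the corresponding function $W_1$ on $\D$. It vanishes near $I_1$ and equals $1$ at $0\in\sigma$. Do the same after rotating $I_1$, $I_2$ and $\sigma$ by each multiple of $\pi/2$, and let $u_k$ be the minimum of the four functions. The rotations of $I_1$ cover $\del\D$. So $u_k$ vanishes near $\del\D$, and its extension by $0$ is Lipschitz on $\C$. By Step 3,
\[u_k(0)=1,\qquad|u_k-u_l|\leq2^{-k}\ \ (l>k),\qquad\osc_{\ov{\interior(\ell)}}u_k\leq2^{-k},\qquad\CE(u_k)=O(2^{k(q-2)}).\]
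Thus $u_k$ converges uniformly to a stream function which satisfies \eqref{eq:approximable}.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}

Call a stream function \emph{$q$-subexponential} if $\limsup_nn^{-1}\log S_n(v,q)\leq0$, and \emph{$q$-decaying} if this inequality is strict. Let $q^-(\kk)$ be the infimum of those $q\geq1$ for which the $\CLE_\kk$ carpet has a $q$-subexponential stream function with positive probability. For $\kk<4$, define $q^+(\kk)$ in the same way using $q$-decaying functions. Put $q^+(4)=q_0$. Then $q^-(\kk)\leq q^+(\kk)$, where for $\kk=4$ we use Propositions~\ref{prop:critical} and~\ref{prop:transfer}(i).

We also have $q^-(\kk)\geq2$. Indeed, a stream function varies by a fixed amount along each of at least a constant times $2^n$ rows of squares, and it is constant on all but $O(4^n)$ squares. By H\"older's inequality, $S_n(v,q)$ is at least a constant times $2^{(2-q)n}$.

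Replacing $v$ by a multiple of $(\pm(v-v(\infty))-t)_+$, for a small $t>0$, we may always assume that $v$ takes values in $[0,1]$ and has compact support in $\D$.

Let $\kk<\wt\kk\leq4$. We couple the carpets $\Uu\supset\wt\Uu$ by constructing $\Uu$ from a soup $\CL$, and $\wt\Uu$ from the union of $\CL$ and an independent soup $\CL'$ of intensity $c(\wt\kk)-c(\kk)$. Let $\beta$ be the exponent of Lemma~\ref{lem:surround} for $\CL'$.

\begin{lemma}\label{lem:sprinkle}
If $q^-(\wt\kk)<\infty$, then $q^+(\kk)\leq q^-(\wt\kk)-\beta/2$.
\end{lemma}
\begin{proof}
Let $q>q^-(\wt\kk)$ and $\ee>0$. By countable additivity, there are constants $r<1$, $M<\infty$, $z_0\in\D$ and an event of positive probability on which $\wt\Uu$ has a stream function $\wt v$ with the following properties. It takes values in $[0,1]$, it is supported in $\ov{B(0,r)}$, and
\[\wt v(z_0)>0,\qquad S_n(\wt v,q)\leq M2^{\ee n}\quad\text{for all }n.\]
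We choose $\wt v$ measurably, using the Jankov--von Neumann theorem \cite[Theorem~18.1]{Kec95}, and set $\wt v=0$ off this event.

Let $v(z)=\E[\wt v(z)\,|\,\CL]$ be the average over $\CL'$. It is continuous, by dominated convergence. It is constant on each hole of $\Uu$, since such a hole lies in a hole of $\wt\Uu$. With positive probability $v(z_0)>0=v(\infty)$, and then $v$ is a stream function for $\Uu$.

If a loop of $\CL'$ surrounds $Q\in\CD_n$, then $\osc_Q\wt v=0$. So by H\"older's inequality and Lemma~\ref{lem:surround},
\[(\osc_Qv)^q\leq\E[\osc_Q\wt v\,|\,\CL]^q\leq(C2^{-\beta n})^{q-1}\,\E[(\osc_Q\wt v)^q\,|\,\CL].\]
Hence $S_n(v,q)\leq C2^{-(\beta(q-1)-\ee)n}$. Let $\theta=\beta/2$. Applying H\"older's inequality to the sum over the $O(4^n)$ relevant squares gives
\[S_n(v,q-\theta)\leq S_n(v,q)^{1-\theta/q}(C4^n)^{\theta/q}\leq C2^{-\zeta n/q},\qquad\zeta=(\beta(q-1)-\ee)(q-\theta)-2\theta.\]
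Since $q\geq2$ and $\theta\leq1/2$, we have $\zeta>0$ for small $\ee$. Thus $v$ is $(q-\theta)$-decaying.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kappa}]
Lemma~\ref{lem:sprinkle} with $\wt\kk=4$ shows that $q^+(\kk)\leq q_0$ for every $\kk$. Applied to a general pair, it then gives $q^+(\kk)<q^-(\wt\kk)$.

\textit{Step 1. The upper bound.} For $\kk=4$, this follows from Propositions~\ref{prop:critical} and~\ref{prop:transfer}(i). Let $\kk<4$ and $q>q^+(\kk)$. A.s.\ one of the i.i.d.\ ensembles in \eqref{eq:copies} has a compactly supported $q$-decaying stream function. Transport it to the corresponding subdomain of $\D$, and extend it by $0$. Conformal maps are bi-Lipschitz on compact sets, so the result is a $q$-decaying stream function $v$ for $\Uu$. By Lemma~\ref{lem:local_sum} we have $\sum_n\Lambda_n(\Uu)S_n(v,q)<\infty$, so $v$ is $q$-approximable by Lemma~\ref{lem:approx}. Proposition~\ref{prop:transfer}(i) now gives $\fq(\Uu)\leq q$, and $\fq(X)\leq q$ for every round uniformization $X$.

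\textit{Step 2. The lower bound.} Let $1\leq q<q^-(\kk)$. A.s.\ $\Uu$ has no $q$-subexponential stream function. Hence $\fq(\Uu)\geq q$. By Lemma~\ref{lem:local_sum} and Proposition~\ref{prop:transfer}(ii), we also have $\fq(X)\geq q$ for every $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cdim}]
Put $d_*=q_0/(q_0-1)$. We have just seen that a.s.\ $\fq(\Uu)\leq q_0$, and $\fq(X)\leq q_0$ for every $X$. Conformal dimension is monotone under inclusion. So Lemma~\ref{lem:cdim} gives (i), and also $\Cdim_{\rm loc}(\Uu)\geq d_*$.

By \eqref{eq:copies} and conformal invariance, $\Cdim_{\rm loc}(\Uu)$ is at least the supremum of infinitely many i.i.d.\ copies of itself. It is therefore a.s.\ equal to its essential supremum $\fd(\kk)$. This is at most the Hausdorff dimension of $\Uu$, and so is less than $2$.

It remains to prove strict monotonicity. Use the coupling above, and fix $r<1$ and $p>\fd(\kk)$. Condition on $\CL$. The set $A=\Uu\cap\ov{B(0,r)}$ carries a metric $d$ as in Lemma~\ref{lem:cover}. Let $\CC$ be the family given by that lemma for $\ee$ and $n_0$, and put $\theta=\beta/3$. For $Q\in\CD_n$, distinguishing the cases $\delta(Q)\geq2^{-3n}$ and $\delta(Q)<2^{-3n}$ shows that
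\[2^{-\beta n}\delta(Q)^{p-\theta}\leq\delta(Q)^p+2^{-3pn}.\]
If a loop of $\CL'$ surrounds $3Q$, then $3Q$ misses $\wt\Uu$. By Lemma~\ref{lem:surround}, and since $p>1$,
\[\E\Big[\sum_{Q\in\CC\colon3Q\cap\wt\Uu\neq\emptyset}\delta(Q)^{p-\theta}\,\Big|\,\CL\Big]\leq C\ee+C\sum_{n\geq n_0}4^n2^{-3n}.\]
The right-hand side tends to $0$ as $\ee\to0$ and $n_0\to\infty$. By Fatou's lemma, $\wt\Uu\cap\ov{B(0,r)}$ a.s.\ has Hausdorff dimension at most $p-\theta$ in the metric $d$. Letting $r\uparrow1$ and $p\downarrow\fd(\kk)$, we conclude that $\fd(\wt\kk)\leq\fd(\kk)-\beta/3$.
\end{proof}

\end{document}
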